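\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}

\title{Connection constants for Schlesinger tau functions of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the ratios of the constant factors in the asymptotics of isomonodromic tau functions of Fuchsian systems of any rank $N$ with any number of poles. The answer is the exponential of a Wess--Zumino volume in $GL_N(\Cb)$ multiplied by three-point factors, which we express through the monodromy matrices by a trace formula. For all rigid spectral types the three-point factor is a product of Barnes functions. This gives a closed formula for the Fuji--Suzuki--Tsuda system in every rank; for $N=2$ it evaluates the Painlev\'e VI constant found by Its, Lisovyy and Prokhorov. We also prove that no finite Barnes function formula exists for general monodromy when $N\ge3$.
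\end{abstract}

\section{Introduction and statement of results}

\subsection{Linear systems}
We study Fuchsian systems of rank $N$,
\begin{equation}\label{sys}
\partial_z\Phi=A(z)\Phi,\qquad A(z)=\sum_{k=1}^n\frac{A_k}{z-a_k},\qquad a_1<\dots<a_n .
\end{equation}
A matrix is \emph{non-resonant} if no two of its eigenvalues differ by a non-zero integer. We assume this of each $A_k$ and of their sum. Multiple eigenvalues and Jordan blocks are allowed.

The poles cut the real line into intervals $I_0,\dots,I_n$, numbered from the left. Fundamental solutions $\Phi_\pm$ in the half-planes $\pm\Im z>0$ satisfy
\begin{equation}\label{rhp}
\Phi_+=\Phi_-g_k\ \text{ on }I_k,\qquad
\Phi_+=H_k(z)(z-a_k)^{L_{k-1,k}}\ \text{ near }a_k,\qquad
\Phi_+=H_\infty(z)z^{L_{0n}}\ \text{ near }\infty .
\end{equation}
Here the $g_k$ are constant, $H_k$ and $H_\infty$ are holomorphic and invertible at the respective points, the powers are principal, and
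\begin{equation}\label{logs}
e^{2\pi iL_{jk}}=g_k^{-1}g_j,\qquad \Tr L_{jk}=\sum_{j<l\le k}\Tr L_{l-1,l}.
\end{equation}
The matrix $g_k^{-1}g_j$ is the monodromy of $\Phi_+$ around $a_{j+1},\dots,a_k$. We place $g_0,\dots,g_n$ at the vertices of a polygon, whose sides then correspond to the singular points. For given $g_k$ and $L_{jk}$, conditions \eqref{rhp} form a Riemann--Hilbert problem. Its solution, if it exists, is unique up to a constant left factor.

\subsection{Tau function}
Moving the poles with fixed data gives a solution of the Schlesinger equations. Its tau function \cite{JMU} is defined up to a constant factor by
\[
d_a\ln\tau=\sum_{j<k}\Tr A_jA_k\;d_a\ln(a_k-a_j),
\]
and it is analytic as long as the poles are distinct \cite{Mal}.

The maximal degenerations of the configuration $a_1<\dots<a_n$ correspond to triangulations of the polygon. Fix two triangulations $T,T'$. Let $\cM$ be the manifold of data consisting of $g_0,\dots,g_n\in GL_N(\Cb)$ and non-resonant matrices $L_{jk}$ satisfying \eqref{logs}, one for each side and for each diagonal of $T$ or $T'$. A triangle $(ijk)$, $i<j<k$, carries a three-point problem with jumps $g_i,g_j,g_k$ and poles $0,1,\infty$. Put
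\[
\delta_{ijk}=\tfrac12\Tr\left(L_{ik}^2-L_{ij}^2-L_{jk}^2\right).
\]
Let $\cM^\circ\subset\cM$ be the set where the three-point problems of all triangles of $T$ and $T'$ are solvable. A point of $\cM^\circ$ is \emph{admissible} if, for every diagonal, the real parts of the eigenvalues of $L_{jk}$ differ by less than $1$.

For admissible data and $(l-1,l,l+1)\in T$, the function $(a_{l+1}-a_l)^{-\delta_{l-1,l,l+1}}\tau$ has a limit as $a_{l+1}\to a_l$. This limit is a tau function for the polygon without the vertex $l$ (Proposition~\ref{collision}). Removing the triangles of $T$ one at a time, we end with a number $\cC_T\neq0$.

\subsection{Connection problem}
The problem is to express the ratio
\[
\Upsilon=\cC_{T'}/\cC_T
\]
through the monodromy data. The basic case has poles $0,t,1,\infty$ and $T=\{012,023\}$, $T'=\{013,123\}$. Then
\begin{equation}\label{fourpt}
\tau\simeq\cC_0\,t^{\delta_{012}}\quad(t\to0),\qquad
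\tau\simeq\cC_1(1-t)^{\delta_{123}}\quad(t\to1),\qquad \Upsilon=\cC_1/\cC_0 .
\end{equation}

For $N=2$ this is the Painlev\'e VI constant problem. Its solution in Barnes functions was conjectured in \cite{ILT} and proved by Its, Lisovyy and Prokhorov \cite[Theorem A]{ILP}. Later evaluations concern Painlev\'e I \cite{LR}, Painlev\'e V (conjecturally) \cite{LNR}, inhomogeneous Painlev\'e II \cite{ILTZ} and the one-punctured torus \cite{DDG}. All of these are rank two problems. For $N>2$, the method of \cite{ILP} expresses $d\ln\Upsilon$ through the solutions of four three-point inverse monodromy problems, and these solutions are not known explicitly.

\subsection{Summary of results}
Let $\cD\subset\cM$ be the domain where every $g_k+g_k^*$ is positive definite and every $2\pi iL_{jk}$ is the principal logarithm. It is convex in the coordinates $g_k$ and contains the trivial data $g_k=1$. On $\cD$ all convex combinations of the $g_k$ are invertible, and all points of $\cD$ are admissible (Lemma~\ref{vanishing}).

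Let $\mathcal H$ be the scalar Hardy space of the upper half-plane. For a bounded operator $K$ on $\mathcal H$, define its kernel for $\Im z>0>\Im w$ by
\[
K(z,w)=(Ke_w)(z),\qquad e_w(x)=\frac1{2\pi i(w-x)} .
\]
Let $\Pi_0,\Pi_1,\Pi_2$ be the Toeplitz operators on $\mathcal H$ whose symbols are the indicator functions of $(-\infty,0)$, $(0,1)$, $(1,\infty)$. Given $g_0,g_1,g_2$ as in $\cD$, set $X=g_1^{-1}g_0-1$, $Y=g_1^{-1}g_2-1$ and
\begin{gather}
K=\tr\bigl[\ln(1+X\otimes\Pi_0+Y\otimes\Pi_2)-\ln(1+X\otimes\Pi_0)-\ln(1+Y\otimes\Pi_2)\bigr],\label{Kdef}\\
\ln F(g_0,g_1,g_2)=\lim_{R\to\infty}\left[\lim_{y\to+0}\int_{-R}^RK(x+iy,x-iy)\,dx+\delta_{012}\ln R\right].\label{Fdef}
\end{gather}
Here $\tr$ is the partial trace over $\Cb^N$, and $\ln(1+Z)=\int_0^1Z(1+\lambda Z)^{-1}d\lambda$. Thus $\ln F$ is a regularized trace built from the monodromy matrices and two fixed scalar operators.

\begin{mainthm}\label{thA}
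For all $N$ and $n$, the limits in \eqref{Fdef} exist, and on $\cD$
\begin{equation}\label{main}
\Upsilon=\exp\left\{\frac1{12\pi i}\int_\Delta\Tr\left(g^{-1}dg\right)^3\right\}
\frac{\prod_{(ijk)\in T'}F(g_i,g_j,g_k)}{\prod_{(ijk)\in T}F(g_i,g_j,g_k)} .
\end{equation}
Here $g=\sum x_kg_k$ on the simplex $x_k\ge0$, $\sum x_k=1$, and $\Delta$ is any $3$-chain in this simplex with boundary $\sum_{T'}[ijk]-\sum_T[ijk]$. In the case \eqref{fourpt}, $\Delta$ is the tetrahedron $[0123]$.

The manifold $\cM^\circ$ is connected. The right side of \eqref{main} continues to a single-valued holomorphic function without zeros on $\cM^\circ$, and this function equals $\Upsilon$ at every admissible point.
\end{mainthm}

The factor $F$ is multiplicative under direct sums and invariant under simultaneous conjugation of $X,Y$. Near the trivial data it is therefore a function of the residues $A_0,A_1$ of the three-point system. (When the poles are at $0,1$ or at $0,t,1$, we label residues by position.) Let $G$ be the Barnes function, and write
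\[
\tilde G(x)=G(1+x)G(1-x),\qquad \hat G(x)=\frac{G(1+x)}{G(1-x)},\qquad \mathcal G(A)=\det\tilde G(A).
\]

An irreducible pair $(A_0,A_1)$ is \emph{rigid} if $A_0$, $A_1$, $A_0+A_1$ are diagonalizable and the squares of the multiplicities of their eigenvalues sum to $N^2+2$. These multiplicities form its \emph{spectral type}. If $A_0+A_1$ is invertible, factor $A_k=Q_kP_k$ through a space of dimension $\operatorname{rank}A_k$, and call $B=(P_jQ_k)_{j,k=0,1}$ the \emph{Okubo matrix} of the pair. For generic eigenvalues, middle convolution is the passage to the pair with Okubo matrix $B+\mu$, $\mu\in\Cb$. Katz's algorithm reduces every rigid pair to rank one by middle convolutions and scalar shifts $A_k\mapsto A_k+c_k$; see \cite{Katz} and \cite[Appendix]{DR}.

\begin{mainthm}\label{thB}
For rigid pairs with small residues, $F$ is invariant under scalar shifts, $F=1$ in rank one, and
\begin{equation}\label{invariant}
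F^2\,\frac{\mathcal G(A_0)\,\mathcal G(A_1)}{\mathcal G(A_0+A_1)}
\end{equation}
takes the same value on two pairs with Okubo matrices $B$ and $B+\mu$. Hence, for every rigid spectral type and generic eigenvalues, Katz's algorithm computes $F^2$ as a finite product of factors $\tilde G^{\pm1}$ of linear forms in the eigenvalues.

In particular, let one of $A_0,A_1$ have rank one and trace $\kappa$, let the other have eigenvalues $x_i$, and let $A_0+A_1$ have eigenvalues $y_j$. Then
\begin{equation}\label{hyper}
F^2=\frac{\prod_{i,j=1}^N\tilde G(x_i-y_j)}{\tilde G(\kappa)\prod_{i<j}\tilde G(x_i-x_j)\,\tilde G(y_i-y_j)} .
\end{equation}
\end{mainthm}

The Fuji--Suzuki--Tsuda system is the four-point Schlesinger system with two residues of rank one. We take these to be $A_0$ and $A_1$. Put $M_0=g_1^{-1}g_0$, $M_t=g_2^{-1}g_1$, $M_1=g_3^{-1}g_2$. Let $\sigma_i$ and $\bar\sigma_i$ be the eigenvalues of $L_{02}$ and $L_{13}$, that is, the exponents of $M_tM_0$ and $M_1M_t$. Let $\nu_1,\dots,\nu_{2N}$ be the joint list of the $\sigma_i$ and $\bar\sigma_i$, and let $\lambda_1,\dots,\lambda_{2N}$ be the joint list of the eigenvalues of $A_t$ and $A_0+A_t+A_1$. The matrix
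\begin{equation}\label{poly}
(M_0-1)\adj(M_t-x)(M_1-1)
\end{equation}
is a constant matrix times a scalar polynomial in $x$. Generically this polynomial has $N-1$ non-zero roots, which we write as $e^{2\pi i\varsigma_j}$.

\begin{mainthm}\label{thC}
Consider admissible data with $\operatorname{rank}A_0=\operatorname{rank}A_1=1$. If all $\nu_k-\lambda_l\notin\Zb$ and \eqref{poly} has degree $N-1$ and non-zero roots, then
\begin{equation}\label{fst}
\frac{\cC_1}{\cC_0}=\prod_{i=1}^N\prod_{k=1}^{2N}\frac{G(1+\bar\sigma_i-\lambda_k)}{G(1-\sigma_i+\lambda_k)}
\;\prod_{i,j=1}^N\frac{G(1+\sigma_i-\sigma_j)}{G(1+\bar\sigma_i-\bar\sigma_j)}
\;\prod_{j=1}^{N-1}\prod_{k=1}^{2N}\frac{\hat G(\varsigma_j-\nu_k)}{\hat G(\varsigma_j-\lambda_k)},
\end{equation}
for any choice of the logarithms $\varsigma_j$. At the remaining admissible points with these ranks, $\cC_1/\cC_0$ is the limit of the right side.
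\end{mainthm}

No smallness is assumed here. For $N=2$ the rank conditions are achieved by scalar shifts, which do not change $\cC_1/\cC_0$. So Theorem~\ref{thC} covers the whole range of \cite[Theorem A]{ILP}, with a different arrangement of the factors.

One would like a formula of this kind for all monodromy data. Say that a function is \emph{of Barnes type} if it is a finite product of powers of factors $G(x)$, $\Gamma(x)$ and $e^p$. Here each $e^{2\pi ix}$ is an algebraic function of the entries of the $g_k$, and $p$ is a polynomial in logarithms and polylogarithms of algebraic functions. Both \eqref{fst} and the formula of \cite{ILP} have this form.

\begin{mainthm}\label{thD}
For $N\ge3$, the four-point connection constant is not of Barnes type on any non-empty open subset of $\cM^\circ$.
\end{mainthm}

\subsection{Outline of the paper}
Section~\ref{sec2} describes the extended Jimbo--Miwa--Ueno form when two poles collide, and relates its curvature to the Cartan $3$-form. Section~\ref{sec3} proves the trace formula and Theorem~\ref{thA}. Rigid systems and Theorems~\ref{thB} and~\ref{thC} are treated in Section~\ref{sec4}. Theorem~\ref{thD} is proved in Section~\ref{sec5}.

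\subsection{Remarks}
The form $\omega$ and the parametrices of Section~\ref{sec2} come from \cite{ILP}, which builds on \cite{Mal,Ber}. The factorization of $\tau$ through a Widom constant follows \cite{GL,CGL}. Bertola and Korotkin \cite{BK1} computed $d\omega$ in every rank and proposed normalizing $\tau$ by a symplectic potential. Our Proposition~\ref{closed} is a version of their result with a different potential. They evaluated the $N=2$ three-point function in \cite{BK2}. Expansions of tau functions in the monodromy go back to \cite{SMJ}, and related operator determinants occur in \cite{BEV}. Wess--Zumino cocycles were linked to the Drinfeld associator in \cite{ANXZ}.

The relation of the $N=2$ constant to the volume of a tetrahedron was observed in \cite{ILT}. The simplification of a product of two conjugate constants, which underlies Section~\ref{single}, was used for $N=2$ in \cite{ILT,GS}. Barnes structure constants for the Fuji--Suzuki--Tsuda series appear in \cite{GIL}. Formula \eqref{fst} resembles a saddle point value of Le Floch's integral for the Toda braiding kernel \cite{LF}. The description of middle convolution by the Laplace transform is well known, see \cite{Yam}. The example in Section~\ref{sec5} is one of the quasi-permutation monodromies studied in \cite{Kor}.

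We do not treat resonant exponents, the boundary of the admissible set, or irregular singularities.

\section{Extended Jimbo--Miwa--Ueno form}\label{sec2}

\subsection{Riemann--Hilbert problem}
We write $L_k=L_{k-1,k}$, $H_k=H_k(a_k)$, $H_\infty=H_\infty(\infty)$ and $D_p\Psi=\Psi^{-1}\partial_p\Psi$. On the space of data, $d$ denotes the differential with the poles held fixed.

The data define a vector bundle of degree zero on the sphere, and \eqref{rhp} is solvable exactly when this bundle is trivial. By the Birkhoff--Grothendieck theorem, this means that there is no \emph{null vector}: a non-zero row solution $\psi_\pm$ of the jump conditions such that $\psi_+(z-a_k)^{-L_k}$ is holomorphic at $a_k$ and $z\psi_+z^{-L_{0n}}$ is holomorphic at $\infty$. The non-solvable set is locally the zero set of a holomorphic function of the data and the poles. Outside it, the normalized solution is holomorphic in these parameters \cite{Mal}.

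\begin{lemma}\label{vanishing}
On $\cD$, the eigenvalues of all $L_{jk}$ lie in the strip $|\Re\theta|<\frac12$, and \eqref{rhp} is solvable for all real positions of the poles.
\end{lemma}
\begin{proof}
If $g_jv=\mu g_kv$, then $\mu=v^*g_jv/v^*g_kv$, so $|\arg\mu|<\pi$. A null vector therefore lies in the Hardy spaces of the two half-planes. Hence $0=\int\psi_+\psi_-^*dx=\sum_k\int_{I_k}\psi_-g_k\psi_-^*dx$. Taking real parts gives $\psi_-=0$.
\end{proof}

Define
\begin{equation}\label{omega}
\omega=\sum_{k=1}^n\vartheta(H_k,L_k,g_k)-\vartheta(H_\infty,L_{0n},g_n),\qquad
\vartheta(H,L,g)=\Tr L\left(H^{-1}dH-\tfrac12g^{-1}dg\right).
\end{equation}
Since $A_k=H_kL_kH_k^{-1}$ and $\sum A_k=H_\infty L_{0n}H_\infty^{-1}$, this form does not depend on the normalization of $\Phi$. We write $\omega_{ijk}$ for the form of the three-point problem of a triangle.

\begin{lemma}[cf.\ {\cite[Proposition 2.3]{ILP}}]\label{time}
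If $\tau$ is holomorphic in the data, then $d\ln\tau-\omega$ does not depend on the poles.
\end{lemma}
\begin{proof}
Take $H_\infty=1$. Then $\partial_{a_j}\Phi=-A_j\Phi/(z-a_j)$, and so $d_aH_k=\sum_{j\ne k}A_jH_k\,d_a\ln(a_j-a_k)$. For a derivative $\partial$ in the data this gives $d_a\Tr L_kH_k^{-1}\partial H_k=\sum_{j\ne k}\Tr(A_k\partial A_j)\,d_a\ln(a_j-a_k)$. The sum over $k$ is $\partial\,d_a\ln\tau$.
\end{proof}

\subsection{Collision of two poles}
Let $n\ge3$, and put $a=a_l$, $\varepsilon=a_{l+1}-a_l$, $S=L_{l-1,l+1}$, $\delta=\delta_{l-1,l,l+1}$. Let $\Phi^e$ solve the \emph{reduced} problem, in which $g_l$ and $a_{l+1}$ are omitted. Normalize it by $\Phi_+^e=U(z)(z-a)^S$, $U(a)=1$. Let $\Phi^i$ solve the three-point problem of $(l-1,l,l+1)$ with $H^i_\infty=1$. Then
\[
\varepsilon^S\Phi^i_+\Bigl(\frac{z-a}\varepsilon\Bigr)=V(z)(z-a)^S,\qquad
V(z)=\varepsilon^SH^i_\infty\Bigl(\frac{z-a}\varepsilon\Bigr)\varepsilon^{-S}.
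\]
Fix a circle enclosing $a_l,a_{l+1}$ and no other pole, and put $J=UV^{-1}$ on it. Let $W=\det\bigl(\sT(J^{-1})\sT(J)\bigr)$ be the Widom constant, where $\sT(\cdot)$ is the Toeplitz operator on the circle. Suppose that $J$ also factors as $R_-^{-1}R_+$, with $R_+$ and $R_-$ holomorphic and invertible inside and outside the circle. Then $W\ne0$, and by \cite{Wid}, \cite[Theorem 2.3]{CGL},
\begin{equation}\label{widom}
\partial_\varepsilon\ln W=\frac1{2\pi i}\oint\Tr\left\{J^{-1}\partial_\varepsilon J\left(\partial_zV\,V^{-1}+D_zR_+\right)\right\}dz .
\end{equation}

\begin{prop}\label{collision}
Assume that $\Phi^e$ and $\Phi^i$ exist and that the real parts of the eigenvalues of $S$ differ by less than $1$. Then \eqref{rhp} is solvable for small $\varepsilon$, and
\begin{equation}\label{fact}
\tau=\varepsilon^\delta\,W\,\tau^e,
\end{equation}
where $\tau^e$ is a tau function of the reduced problem. As $\varepsilon\to0$, locally uniformly in the data,
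\begin{equation}\label{omegalimit}
W\to1,\qquad\omega=\omega^e+\omega_{l-1,l,l+1}+\ln\varepsilon\;d\delta+o(1).
\end{equation}
\end{prop}
\begin{proof}
Conjugation by $\varepsilon^S$ has norm $O(\varepsilon^{-\mathfrak s})$ for some $\mathfrak s<1$. Hence $V=1+O(\varepsilon^{1-\mathfrak s})$ near the circle, and $W\to1$. The small norm theorem gives a factorization $J=R_-^{-1}R_+$ with $R_-=1+O(\varepsilon^{1-\mathfrak s})$ and $R_+=U+O(\varepsilon^{1-\mathfrak s})$. These estimates are locally uniform in the data, so they may be differentiated. The solution of \eqref{rhp} is $R_-\Phi^e$ outside the circle and $R_+\varepsilon^S\Phi^i((z-a)/\varepsilon)$ inside.

Let $B_0,B_1$ be the residues of the three-point system conjugated by $\varepsilon^S$. They are $O(\varepsilon^{-\mathfrak s})$, and $B_0+B_1=S$, $\Tr B_0B_1=\delta$. Therefore
\[
\partial_\varepsilon\ln\tau=\tfrac12\operatorname{res}_{z=a+\varepsilon}\Tr A^2=\frac\delta\varepsilon+\Tr B_1D_zR_+(a+\varepsilon).
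\]
Also $J^{-1}\partial_\varepsilon J=-\partial_\varepsilon V\,V^{-1}=B_1/(z-a-\varepsilon)$. The term of \eqref{widom} containing $V$ is holomorphic outside the circle and $O(z^{-3})$, so it integrates to zero. Thus $\partial_\varepsilon\ln\tau=\partial_\varepsilon\ln(\varepsilon^\delta W)$. This proves \eqref{fact} with $\tau^e$ independent of $\varepsilon$, first for small $\varepsilon$ and then by analyticity.

The other logarithmic derivatives of $\tau$ at fixed $\varepsilon$ are contour integrals of $\frac12\Tr A^2$ outside the circle. They converge to those of the reduced system, so $\tau^e$ is a tau function. The argument also applies to slightly non-real poles, so its normalization does not change across its real zeros.

For $k=l,l+1$ we have $H_k=R_+(a_k)\varepsilon^SH^i\varepsilon^{-L_k}$, where $H^i$ is the corresponding three-point coefficient. The powers of $\varepsilon$ contribute $\ln\varepsilon\,d\delta$ to $\omega$. The factors $R_+$ contribute
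\[
\Tr B_0R_+^{-1}dR_+(a)+\Tr B_1R_+^{-1}dR_+(a+\varepsilon)=\Tr SR_+^{-1}dR_+(a)+O(\varepsilon^{1-\mathfrak s})=o(1).
\]
The other $H_k$ tend to those of $\Phi^e$. Finally, $\vartheta(1,S,g_{l+1})$ enters $\omega^e$ and $\omega_{l-1,l,l+1}$ with opposite signs. This gives \eqref{omegalimit}.
\end{proof}

For $n=2$, rescaling $z$ gives \eqref{fact} and \eqref{omegalimit} exactly, with $W=1$, $\omega^e=0$ and no condition on $S$. Iterating the proposition and using Lemma~\ref{time}, we obtain $d\ln\tau-\omega=d\ln\cC_T-\sum_T\omega_{ijk}$ on $\cD$. Hence
\begin{equation}\label{dlog}
d\ln\Upsilon=\sum_{T'}\omega_{ijk}-\sum_T\omega_{ijk}.
\end{equation}

\subsection{Curvature}
Let $\chi=\frac13\Tr(g^{-1}dg)^3$ be the closed Cartan form on $GL_N(\Cb)$, so that $\chi(\partial_p,\partial_q,\partial_s)=\Tr D_pg\,[D_qg,D_sg]$. Define a $1$-form on $\cD$ by integrating over the straight triangle with vertices $g_i,g_j,g_k$:
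\[
\beta_{ijk}(\partial)=\int_{[ijk]}\iota_\partial\chi .
\]
The same definition applies to any family of surfaces. If $\gamma(s)$ is the boundary loop, Stokes' theorem gives
\begin{equation}\label{dbeta}
d\beta(\partial_p,\partial_q)=-\oint\Tr D_s\gamma\,[D_p\gamma,D_q\gamma]\,ds .
\end{equation}

\begin{prop}\label{closed}
The form $\hat\omega_{012}=\omega_{012}-\frac1{4\pi i}\beta_{012}$ is closed on $\cD$.
\end{prop}
\begin{proof}
Take a family of data with parameters $p,q$, and put $\rho(\Psi)=\Tr(D_p\Psi\,\partial_zD_q\Psi)\,dz$. If $g$ does not depend on $z$, then
\begin{equation}\label{rhojump}
\rho(\Psi g)-\rho(\Psi)=\partial_z\Tr\bigl(D_pg\,D_q(\Psi g)\bigr)dz .
\end{equation}
Apply Cauchy's theorem to $\rho(\Phi_\pm)$ in the half-planes with neighborhoods of $0,1,\infty$ removed, and add the results. By \eqref{rhojump} the real segments give only endpoint terms. So the sum of three local contributions is zero.

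Near $a_k$ put $\ell=\ln(z-a_k)$, $L=L_k$, and write $\Phi_\pm=HE_\pm$ with $E_+=e^{\ell L}$, $E_-=e^{\ell L}g_k^{-1}$. For $E=E_\pm$, the relation $\partial_\ell(\partial_pE\,E^{-1})=\partial_pL+[L,\partial_pE\,E^{-1}]$ gives
\[
\rho(HE)=\rho(E)+\Bigl\{\Tr(D_pH\,\partial_\ell D_qH)-d\Tr(LH^{-1}dH)(\partial_p,\partial_q)+\partial_\ell\Tr(\partial_pE\,E^{-1}D_qH)\Bigr\}d\ell .
\]
Integrate clockwise around $a_k$. The first term in braces gives zero. The third cancels the part of the endpoint terms that contains $H$. The local contribution is therefore $2\pi i\,d\Tr(L_kH_k^{-1}dH_k)(\partial_p,\partial_q)+b$, where
\[
b=\Tr(D_pg_{k-1}D_qE_+)\big|_{\ell''}-\Tr(D_pg_kD_qE_+)\big|_{\ell'}-\int_{\ell'}^{\ell''}\rho(E_+)-\int_{\ell''-2\pi i}^{\ell'}\rho(E_-),
\]
with $\ell'=\ln r$ and $\ell''=\ln r+\pi i$ for a circle of radius $r$. By \eqref{rhojump}, $b$ depends on neither $\ell'$ nor $\ell''$. Setting both to zero, we find
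\[
b=-\int_0^1\Tr(D_p\gamma\,\partial_qD_s\gamma)\,ds,\qquad\gamma(s)=g_ke^{2\pi i(1-s)L_k}.
\]
The point $\infty$ gives the same expression with the opposite sign. The three paths form a loop $\gamma$ through $g_0,g_1,g_2$. Let $\omega_+$ be \eqref{omega} without the terms $g^{-1}dg$. Antisymmetrizing in $p,q$, we get
\[
4\pi i\,d\omega_+(\partial_p,\partial_q)=\oint\Tr(D_p\gamma\,\partial_qD_s\gamma-D_q\gamma\,\partial_pD_s\gamma)\,ds
=-d\alpha(\partial_p,\partial_q)-\oint\Tr D_s\gamma\,[D_p\gamma,D_q\gamma]\,ds,
\]
where $\alpha=\oint\Tr(D_s\gamma\,\gamma^{-1}d\gamma)\,ds$. On the $k$-th side $D_s\gamma=-2\pi iL_k$, so $\omega_++\alpha/4\pi i$ differs from $\omega_{012}$ by an exact form. Thus $4\pi i\,d\omega_{012}$ equals the right side of \eqref{dbeta} for the loop $\gamma$.

It remains to straighten the sides. With $M=g_k^{-1}g_j$, join $g_kM^{1-s}$ to $g_k((1-s)M+s)$ by interpolating linearly between the principal logarithms of the second factors. On the resulting surface the two logarithmic derivatives commute, so its form $\beta$ vanishes. By \eqref{dbeta} the loop integral does not change.
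\end{proof}

\section{Three-point factor}\label{sec3}

\subsection{Trace formula}
In the next two lemmas $n=2$, and all eigenvalues of $L_{01},L_{12},L_{02}$ satisfy $|\Re\theta|<\frac12$. Let $g(x)=g_k$ on $I_k$, and let $\sT=\sum_kg_k\otimes\Pi_k$ be the Toeplitz operator with this symbol.

\begin{lemma}\label{toeplitz}
The operator $\sT$ is Fredholm of index zero. It is invertible if and only if \eqref{rhp} is solvable, and then
\begin{equation}\label{kernel}
\sT^{-1}(z,w)=\frac{\Phi_+(z)^{-1}\Phi_-(w)}{2\pi i(w-z)}
=\frac1{2\pi i}\left(\frac1{w-z}+D_z\Phi_+(x)+o(1)\right)g_k^{-1}\quad\text{as }z,w\to x\in I_k .
\end{equation}
\end{lemma}
\begin{proof}
Fill the three jumps of the symbol by straight segments. The determinant does not vanish on the resulting loop, and its winding number is zero by \eqref{logs}. The first claim is then the Gohberg--Krupnik criterion, see \cite{BS}. If $\psi_\pm$ is a null vector, then $\psi_-^*$ is orthogonal to the range of $\sT$. If $\Phi$ exists, then $f=\Phi_+^{-1}\Phi_-(w)e_w$ has entries in $\mathcal H$, and $gf-e_w=(\Phi_-^{-1}\Phi_-(w)-1)e_w$ lies in the Hardy space of the lower half-plane. So $\sT f=e_w$. The range is dense, and \eqref{kernel} follows.
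\end{proof}

\begin{lemma}\label{cauchy}
Let $I_{r,R}$ be $[-R,R]$ with the $r$-neighborhoods of $0$ and $1$ removed, and let $\partial$ be a derivative in the data. As $r\to0$ and $R\to\infty$, locally uniformly on the solvable set,
\[
\frac1{2\pi i}\int_{I_{r,R}}\Tr(D_z\Phi_+\,g^{-1}\partial g)\,dx=\omega_{012}(\partial)+\frac{\ln r}2\,\partial\Tr(L_{01}^2+L_{12}^2)-\frac{\ln R}2\,\partial\Tr L_{02}^2+o(1).
\]
\end{lemma}
\begin{proof}
The integrand is the jump of $\Tr(D_z\Phi\,\Phi^{-1}\partial\Phi)$. By Cauchy's theorem, its integral is the sum of the counterclockwise integrals of this function over the two small circles, minus the one over the large circle. In the notation of the proof of Proposition~\ref{closed}, the function near $a_k$ is
\[
\Tr\Bigl(D_zH+\frac L{z-a_k}\Bigr)\bigl(H^{-1}\partial H+\partial E_\pm E_\pm^{-1}\bigr).
\]
Since $\partial E_\pm E_\pm^{-1}=O(r^{-\mathfrak s})$ with $\mathfrak s<1$, the terms with $D_zH$ contribute $o(1)$. Next, $\Tr L\,\partial E_+E_+^{-1}=\ell\Tr L\partial L$, and for $E_-$ there is an extra term $-\Tr Lg_k^{-1}\partial g_k$. So the circle gives $2\pi i\,[\vartheta(H_k,L_k,g_k)(\partial)+\ln r\Tr L\partial L]+o(1)$. The large circle is treated in the same way.
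\end{proof}

\begin{prop}\label{trace}
The limits \eqref{Fdef} exist on $\cD$, and $d\ln F=\hat\omega_{012}$, $F(1,1,1)=1$.
\end{prop}
\begin{proof}
By Proposition~\ref{closed} and convexity, $\hat\omega_{012}$ has a primitive vanishing at $(1,1,1)$. This primitive vanishes whenever $g_0=g_1=g_2$, because $\hat\omega_{012}$ restricts to zero there. We compute it along the path $g_k(\lambda)=(1-\lambda)g_1+\lambda g_k$. The triangle moves within its own plane, so $\beta_{012}$ vanishes on the path. With $\partial=\lambda\partial_\lambda$, the primitive is $\int_0^1\omega_{012}(\partial)\,d\lambda/\lambda$.

A constant left factor does not affect $\omega_{012}$. We may therefore take $g_1=1$, $g_0=1+\lambda X$, $g_2=1+\lambda Y$, and then $g^{-1}\partial g=1-g^{-1}$. For any quantity $f$ depending on a triple, put
\[
\langle f\rangle=f(g_0,1,g_2)-f(g_0,1,1)-f(1,1,g_2)+f(1,1,1).
\]
Then $K=-\int_0^1\langle\tr\sT^{-1}\rangle\,d\lambda/\lambda$. We have $\langle g^{-1}\rangle=0$ on each interval, and $\langle\Tr D_z\Phi_+\rangle=0$ by Liouville's formula. So \eqref{kernel} gives, for $x\ne0,1$,
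\begin{equation}\label{diag}
-\lim_{y\to+0}\langle\tr\sT^{-1}\rangle(x+iy,x-iy)=\frac1{2\pi i}\bigl\langle\Tr D_z\Phi_+\,g^{-1}\partial g\bigr\rangle .
\end{equation}
The convergence is bounded on $[-R,R]$. Indeed, near $0$, for $z=x+iy$ and $w=\bar z$,
\[
\Tr\Phi_+(z)^{-1}\Phi_-(w)=\Tr H(z)^{-1}H(w)\,w^Lz^{-L}=\Tr w^Lz^{-L}+O(y),
\]
because $w^Lz^{-L}$ is bounded. The main term depends only on $g_0$ and cancels in $\langle\cdot\rangle$. The same holds near $1$, where the extra factor $g_2^{-1}$ commutes with $L_{12}$.

The three degenerate problems have solutions $z^{L_{01}}$, $(z-1)^{L_{12}}$ and $1$, for which $\omega=0$. Moreover $\langle\Tr(L_{01}^2+L_{12}^2)\rangle=0$ and $\frac12\langle\Tr L_{02}^2\rangle=\delta_{012}$. By Lemma~\ref{cauchy}, the integral of \eqref{diag} over $[-R,R]$ is
\[
\omega_{012}(\partial)-\ln R\;\partial\delta_{012}+o(1).
\]
All these functions are holomorphic in $\lambda$ near $[0,1]$ and vanish at $\lambda=0$, and the limits are uniform in $\lambda$. We may thus integrate against $d\lambda/\lambda$. This identifies the primitive with \eqref{Fdef}.
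\end{proof}

\subsection{Connection constant. Proof of Theorem \ref{thA}}
By Stokes' theorem, $d\int_\Delta\chi=\sum_{T'}\beta_{ijk}-\sum_T\beta_{ijk}$. Together with \eqref{dlog} and Proposition~\ref{trace}, this shows that the two sides of \eqref{main} have the same logarithmic differential on $\cD$. Both equal $1$ at the trivial data, so \eqref{main} holds on $\cD$.

\begin{lemma}\label{connected}
The manifold $\cM$ is connected. For $n=3$, so is its submanifold $\mathcal F$ on which $L_{01}$ and $L_{23}$ have rank one.
\end{lemma}
\begin{proof}
It suffices to work over the connected dense set of $(g_k)$ where the matrix $g_k^{-1}g_j$ of every edge has simple spectrum. The ordered lists of logarithms of eigenvalues form a covering of this set with group $\prod_{\rm edges}(\Zb^N\rtimes S_N)$. Its monodromy group projects onto each factor, since the matrix of one edge can be moved along an arbitrary loop.

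For a given edge there are points where its matrix has one $2\times2$ Jordan block and otherwise simple spectrum, while all other edges have simple spectrum. A small loop around such a point exchanges two eigenvalues on this edge and acts trivially on the others. Commutators with this loop and its conjugates generate all translations with zero sum in the given factor. Hence two choices of the $L_{jk}$ with the same traces can be joined by a path. The traces are adjusted by loops along which the $\det g_k$ wind.

For $\mathcal F$, take $g_2$, $M_t$, $L_{01}$, $L_{23}$ as coordinates on the base, and apply the same argument to $M_t$, $M_tM_0$, $M_1M_t$, $M_1M_tM_0$. The required points exist because a generic rank one perturbation of a cyclic matrix has simple spectrum. The one remaining trace is adjusted by the winding of $\det M_t$.
\end{proof}

The set $\cM^\circ$ is the complement of a proper analytic subset of $\cM$, so it is connected too. Fix the poles $a$, the two orders of removal and the circles. Let $\cZ_a\subset\cM^\circ$ be the set where the original problem, or one of the reduced problems met in the two removals, is not solvable. It is analytic and does not meet $\cD$. The function
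\[
\Upsilon_a=\prod_T\varepsilon^\delta W\Big/\prod_{T'}\varepsilon^\delta W
\]
is holomorphic and non-zero on the connected set $\cM^\circ\setminus\cZ_a$. By \eqref{fact} it equals $\Upsilon$ at the admissible points of this set. It satisfies \eqref{dlog} on $\cD$, and hence everywhere. The right side of \eqref{dlog} is holomorphic on $\cM^\circ$, so $\Upsilon_a$ extends to $\cM^\circ$ without zeros. The extension does not depend on $a$, since it is given by \eqref{main} on $\cD$.

Finally, fix admissible data. By Proposition~\ref{collision} and induction, each of the problems involved is solvable for some position of the poles, and hence for generic positions. So the data lie outside $\cZ_a$ for some $a$. This proves Theorem~\ref{thA}. We keep the notation $\Upsilon$ for the extension; it satisfies \eqref{dlog} on all of $\cM^\circ$. \qed

\begin{rmk}
The sign and normalization in \eqref{main} can be checked at the lowest order. Since $F=1$ for diagonal $X,Y$, the expansion of $\ln F$ begins in degree four. The tetrahedron then gives $\ln\Upsilon=\frac{\pi^2}3c+O(\|A\|^4)$ with $c=\Tr A_0[A_t,A_1]$. The Schlesinger equations give $\partial_t\Tr A_0A_t=c/(1-t)$ and $\partial_t\Tr A_tA_1=c/t$, and integrating $\partial_t\ln\tau$ yields the same value $2\zeta(2)c$.
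\end{rmk}

\section{Rigid systems}\label{sec4}

\subsection{Single-valued solution}\label{single}
By analyticity, it is enough to prove Theorem~\ref{thB} along rays $(sA_0,sA_1)$ for small $s\neq0$, with $\mu$ and $c_k$ scaled by $s$ as well. We absorb $s$ into the notation, and $d$ is now the differential in $s$. Put $\Lambda=A_0+A_1$, and normalize by $H_\infty=1$, $g_1=1$.

To first order in $s$ we have $(X,Y)=2\pi i(A_0,-A_1)$, so the monodromy is irreducible. The transposed data $\check g_k=g_k^{\mathrm t}$ have the same local conjugacy classes. An irreducible triple whose centralizers have total dimension $N^2+2$ is determined up to conjugation by these classes \cite[Theorem 1.1.2]{Katz}. Hence $\check g_k=bg_kb^{-1}$, where $b$ is unique up to a scalar and can be chosen locally holomorphic in $s$. It follows that $F(\check g)=F(g)$, and that $\check\Phi_\pm=\Phi_\pm b^{-1}$ solves the transposed problem. Transposition changes the sign of $\chi$, so Proposition~\ref{trace} gives $2\,d\ln F=\omega+\check\omega$.

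Define $h(z)=\Phi_\pm(z)\check\Phi_\mp(\bar z)^{\mathrm t}$ for $\pm\Im z>0$. This function has no jumps, and
\[
\partial_zh=A(z)h,\qquad\partial_{\bar z}h=hA(\bar z)^{\mathrm t}.
\]
At a singular point with local data $(H,L,g)$ as in \eqref{omega}, we have $\check L^{\mathrm t}=gLg^{-1}$. Therefore, near $z=k\in\{0,1\}$,
\begin{equation}\label{hlocal}
h=\bigl(1+O(z-k)\bigr)\,|z-k|^{2A_k}\,\sN_k\,\bigl(1+O(\bar z-k)\bigr),\qquad\sN_k=Hg^{-1}\check H^{\mathrm t},\qquad A_k\sN_k=\sN_kA_k^{\mathrm t},
\end{equation}
with holomorphic and antiholomorphic outer factors. The same holds at $\infty$ with $|z|^{2\Lambda}\sN_\infty$. Differentiating the product that defines $\sN_k$ gives $\Tr A_k\,d\sN_k\sN_k^{-1}=\vartheta(H,L,g)+\vartheta(\check H,\check L,\check g)$. Thus
\begin{equation}\label{norms}
2\,d\ln F=\sum_{k=0,1}\Tr A_k\,d\sN_k\sN_k^{-1}-\Tr\Lambda\,d\sN_\infty\sN_\infty^{-1}.
\end{equation}

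By Liouville's formula, $\sN_0,\sN_1,\sN_\infty$ have the same determinant. A scalar shift multiplies $h$ by $\mathrm{const}\cdot|z|^{2c_0}|z-1|^{2c_1}$, and so it leaves \eqref{norms} unchanged. Hence $F$ is invariant under shifts. In rank one the residues can be shifted to zero, so $F=1$.

\subsection{Middle convolution. Proof of Theorem \ref{thB}}
Let $P=\binom{P_0}{P_1}$ and $Q=(Q_0,Q_1)$, with $P$ fixed and $Q$ proportional to $s$. Let $Z$ be the block matrix $\operatorname{diag}(0,1)$. Then $A(z)=Q(z-Z)^{-1}P$, $B=PQ$ and $\Lambda=QP$. The block diagonal part $\Theta=\operatorname{diag}(\Theta_0,\Theta_1)$ of $B$ carries the non-zero eigenvalues of $A_0$ and $A_1$. The function
\[
u=(z-Z)^{-1}PhP^{\mathrm t}(\bar z-Z)^{-1}
\]
satisfies $\partial_z((z-Z)u)=Bu$ and $\partial_{\bar z}(u(\bar z-Z))=uB^{\mathrm t}$.

Near $z=k$, decompose \eqref{hlocal} according to the eigenvalues $\theta$ of $A_k$. Each term solves these equations. The term with $\theta=0$ is smooth, because $P_k$ kills $\ker A_k$. The other terms are $|z-k|^{2\theta-2}$ times smooth functions, with $\theta\notin\Zb$. We define them as distributions by analytic continuation in $\theta$. This commutes with differentiation and with multiplication by smooth functions, so the equations hold for tempered distributions. The Fourier transform $\hat u(\zeta)=\frac1\pi\int e^{\zeta z-\bar\zeta\bar z}u\,d^2z$ therefore satisfies, for $\zeta\ne0$,
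\begin{equation}\label{dual}
\partial_\zeta\hat u=(Z-B/\zeta)\,\hat u,\qquad\partial_{\bar\zeta}\hat u=-\hat u\,(Z+B^{\mathrm t}/\bar\zeta).
\end{equation}

The transform of $|z|^{2\theta-2}$ is $\gamma(\theta)|\zeta|^{-2\theta}$, where $\gamma(\theta)=\Gamma(\theta)/\Gamma(1-\theta)$. The behavior of $\hat u$ at large $\zeta$ is determined by the singularities of $u$ at $0$ and $1$. As all exponents are small,
\[
\hat u=e^{(\zeta-\bar\zeta)Z}|\zeta|^{-2\Theta}\,\Xi_\infty+O(|\zeta|^{-1/2}),\qquad\Xi_\infty=\bigoplus_{k=0,1}\gamma(\Theta_k)P_k\sN_kP_k^{\mathrm t}.
\]
The matrix $\Xi_\infty$ is invertible by the last relation in \eqref{hlocal}. At $\zeta=0$, equations \eqref{dual} and single-valuedness give
\[
\hat u=|\zeta|^{-2B}\,\Xi_0+O(|\zeta|^{1/2}),\qquad B\Xi_0=\Xi_0B^{\mathrm t}.
\]
On the other hand, $u=P|z|^{2\Lambda-2}\sN_\infty P^{\mathrm t}+O(|z|^{-11/4})$ at infinity. Hence $\hat u=P|\zeta|^{-2\Lambda}\gamma(\Lambda)\sN_\infty P^{\mathrm t}+\mathrm{const}+O(|\zeta|^{1/2})$. Comparing the two expansions, we get $B\bigl(\Xi_0-P\gamma(\Lambda)\sN_\infty P^{\mathrm t}\bigr)=0$. Liouville's formula for \eqref{dual} gives $\det\Xi_0=\det\Xi_\infty$.

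Consider the form
\[
\eta=\Tr\Theta\,d\Xi_\infty\Xi_\infty^{-1}-\Tr B\,d\Xi_0\Xi_0^{-1}.
\]
The kernels and images of $A_k$ and $B$ do not depend on $s$, and the blocks of $\sN_k$ and $\Xi_0$ on the kernels do not contribute to \eqref{norms} or to $\eta$. Since $x\,d\ln\gamma(x)=d(\ln\tilde G(x)+x^2-x)$, $\Tr\Theta=\Tr\Lambda$ and $\Tr\Lambda^2=\Tr B^2$, we obtain
\begin{equation}\label{eta}
\eta=d\ln\left(F^2\frac{\mathcal G(A_0)\mathcal G(A_1)}{\mathcal G(\Lambda)}\right)+d\Tr(\Theta^2-B^2).
\end{equation}

Let primes refer to a rigid pair with Okubo matrix $B+\mu$. Both $\hat u'$ and $|\zeta|^{-2\mu}\hat u$ solve \eqref{dual} with $B+\mu$. So $E=\hat u'\,(|\zeta|^{-2\mu}\hat u)^{-1}$ is holomorphic in $\Cb\setminus\{0\}$. It is $O(|\zeta|^{-1/2})$ at $0$ and $O(|\zeta|^{1/2})$ at $\infty$, hence constant. By \eqref{dual} it commutes with $Z$ and $B$, and then $\Xi'_0=E\Xi_0$, $\Xi'_\infty=E\Xi_\infty$. Therefore
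\[
\eta'-\eta=\Tr(\Theta-B)\,dE\,E^{-1}+\mu\,d\ln\frac{\det\Xi_\infty}{\det\Xi_0}=0,
\]
since $E$ is block diagonal and $\Theta-B$ is block off-diagonal. The last term of \eqref{eta} is unchanged by $B\mapsto B+\mu$. So the two values of \eqref{invariant} have a ratio independent of $s$. Letting $s\to0$ shows that they are equal.

To prove \eqref{hyper}, shift so that $x_N=0$, and take $\mu=-y_N$. The new pair is of the same kind and has rank $N-1$. Its parameters are $x_i-y_N$, $y_i-y_N$ for $i<N$, and $\kappa-y_N$. By \eqref{invariant},
\[
\frac{F^2}{F'^2}=\frac{\tilde G(\kappa-y_N)}{\tilde G(\kappa)}\prod_{j=1}^N\tilde G(y_j)\prod_{i<N}\frac{\tilde G(x_i-y_N)}{\tilde G(x_i)\,\tilde G(y_i-y_N)} .
\]
The right side of \eqref{hyper} obeys the same recursion and equals $1$ for $N=1$. This proves \eqref{hyper} for generic eigenvalues, and the general case follows by continuity. \qed

\subsection{Fuji--Suzuki--Tsuda system. Proof of Theorem \ref{thC}}
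First take generic data in $\mathcal F$ close to the trivial data. After multiplying $g_2,g_3$ by a common phase close to $1$, we may assume $|\Re\varsigma_j|<\frac12$. Note that $\sum\nu_k=\sum\lambda_k$ by \eqref{logs}. All four triangles are of the type \eqref{hyper}. The factors $\tilde G(\kappa)$ cancel, and the ratio of three-point factors in \eqref{main} is
\begin{equation}\label{faces}
\prod_{i,k}\left[\frac{\tilde G(\bar\sigma_i-\lambda_k)}{\tilde G(\sigma_i-\lambda_k)}\right]^{1/2}\prod_{i,j}\frac{G(1+\sigma_i-\sigma_j)}{G(1+\bar\sigma_i-\bar\sigma_j)} .
\end{equation}

Write $g_1-g_0=uv$ and $g_3-g_2=u'v'$, with columns $u,u'$ and rows $v,v'$. Multiplying $g$ by a scalar function does not change $\chi$. So the tetrahedron can be parametrized by
\[
g=g_0+s\,uv+\xi(g_2+r\,u'v'),\qquad 0\le s,r\le1,\quad0<\xi<\infty,
\]
where $(s,\xi,r)$ is positively oriented. The polynomials $b(\xi)=v\adj(g)u'$ and $c(\xi)=v'\adj(g)u$ are bordered determinants, and row and column operations show that they do not depend on $s,r$. Taking $s=1$, $r=0$, we see that the roots of $b$ are $-e^{2\pi i\varsigma_j}$. Differentiation gives
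\[
\partial_s\partial_r\ln\det g=-\frac{\xi bc}{(\det g)^2},\qquad
\chi(\partial_s,\partial_\xi,\partial_r)=-\frac{\xi bc}{(\det g)^2}\,\partial_\xi\ln\frac bc .
\]
Put $p_\nu=\prod_k(\xi+e^{2\pi i\nu_k})$ and $p_\lambda=\prod_k(\xi+e^{2\pi i\lambda_k})$. Integrating over $s$ and $r$, we find
\[
\int_\Delta\chi=\int_0^\infty\varphi\;d\ln\frac bc,\qquad\varphi=\ln\frac{p_\nu}{p_\lambda}.
\]
Since $\det g$ is affine in each of $s,r$, the formula for $\partial_s\partial_r\ln\det g$ also gives
\begin{equation}\label{bc}
-\xi bc=\det(g_2g_3)\,(p_\nu-p_\lambda).
\end{equation}
Hence $d\ln(b/c)=d\ln(\xi b^2/p_\lambda)-d\ln(e^\varphi-1)$. The last term contributes nothing, because $\varphi$ is small and vanishes at both ends.

Set $\xi=e^w$ and $f_x(w)=\ln\cosh(w/2-\pi ix)$. Then $\varphi=\sum_k(f_{\nu_k}-f_{\lambda_k})$ and
\[
\int_\Delta\chi=2\sum_{j=1}^{N-1}I(\varsigma_j)-\sum_{l=1}^{2N}I(\lambda_l),\qquad I(y)=\int_{-\infty}^\infty\varphi\,df_y .
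\]
To evaluate $I(y)$, vary the $\nu_k$ with their sum fixed, and use
\begin{gather*}
\int_{-\infty}^\infty\bigl[\tanh(\tfrac w2-\pi ix)\tanh(\tfrac w2-\pi iy)-1\bigr]dw=-4\pi(x-y)\cot\pi(x-y),\\
d\ln\hat G(x)=(\ln2\pi-\pi x\cot\pi x)\,dx .
\end{gather*}
Since $I(y)=0$ for $\nu=\lambda$, this gives $I(y)=-2\pi i\sum_k\ln\bigl[\hat G(\nu_k-y)/\hat G(\lambda_k-y)\bigr]$. As $\hat G(-x)=1/\hat G(x)$, we conclude that
\[
\exp\left\{\frac1{4\pi i}\int_\Delta\chi\right\}=\prod_{k,l}\hat G(\nu_k-\lambda_l)^{1/2}\prod_{j,k}\frac{\hat G(\varsigma_j-\nu_k)}{\hat G(\varsigma_j-\lambda_k)} .
\]
Multiplying by \eqref{faces} gives \eqref{fst} on an open subset of $\mathcal F$.

Now let $\mathcal F^\circ\subset\mathcal F\cap\cM^\circ$ be defined by the two genericity conditions of the theorem. It is dense in $\mathcal F$, and it is connected by Lemma~\ref{connected}. The identity \eqref{bc} is algebraic and holds throughout $\mathcal F$. It shows that $p_\nu=p_\lambda$ at each root of $b$, and this common value is non-zero because $\nu_k-\lambda_l\notin\Zb$. So all factors in \eqref{fst} are finite and non-zero. Since $\hat G(x+1)=-\pi\hat G(x)/\sin\pi x$, the shift $\varsigma_j\mapsto\varsigma_j+1$ multiplies \eqref{fst} by the value of $p_\lambda/p_\nu$ at a root of $b$, which is $1$. The right side of \eqref{fst} is also symmetric in each family of parameters. It is thus single-valued and holomorphic on $\mathcal F^\circ$, and it equals $\Upsilon$ there by Theorem~\ref{thA}. The last claim follows from the continuity of $\Upsilon$. \qed

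\section{Non-rigid systems}\label{sec5}

\subsection{Poles of the connection constant}
Let $\cZ_{ijk}$ be the set where the three-point problem of $(ijk)$ is not solvable.

\begin{lemma}\label{residue}
Consider a small holomorphic disk of data with exponents in the strip $|\Re\theta|<\frac12$ that meets $\cZ_{012}$ only at its center. Then the integral of $\omega_{012}$ over its boundary is non-zero.
\end{lemma}
\begin{proof}
By Lemma~\ref{toeplitz}, $\sT$ is a holomorphic Fredholm family that fails to be invertible exactly at the center. The Gohberg--Sigal theorem \cite{GoS} states that the principal part of $\sT^{-1}$ then has finite rank, and that $\frac1{2\pi i}\Tr\oint\sT^{-1}d\sT$ is a positive integer. The operators $K_k=\oint\sT^{-1}dg_k$ have finite rank, so
\[
\Tr\oint\sT^{-1}d\sT=\sum_k\Tr K_k\Pi_k=\sum_k\int_{I_k}\tr K_k(x+i0,x-i0)\,dx .
\]
The singular term of \eqref{kernel} is holomorphic in the disk and drops out of $K_k$. The integrand is therefore $\frac1{2\pi i}\oint\Tr(D_z\Phi_+\,g_k^{-1}dg_k)$. By Lemma~\ref{cauchy}, the sum equals $\oint\omega_{012}$.
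\end{proof}

\subsection{An elliptic example. Proof of Theorem \ref{thD}}
The curve $w^3=z(z-1)$ has genus one and is totally ramified over $0,1,\infty$. Take a flat line bundle on it with holonomies $(y_1,y_2)\in(\Cb^\times)^2$. Its direct image on the $z$-plane is described by $3\times3$ monomial matrices $g_0,g_1,g_2$, whose non-zero entries are Laurent monomials in $y_1,y_2$. The principal logarithms $L_{jk}$ have eigenvalues $0,\pm\frac13$. For $N>3$, add an identity block. Put $g_3=g_2$. We call this two-parameter family of data the \emph{torus}.

A null vector for $(012)$ is the same as a meromorphic section $f$ of the flat line bundle with at most simple poles over $0,1$, no other poles, and at least a double zero over $\infty$. Equivalently, $wf$ is a holomorphic section. Such a section has no zeros, so its logarithmic differential is $c\,dz/w^2$. Hence the torus meets $\cZ_{012}$ along the curve
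\[
\mathcal E=\{(e^{c\varpi_1},e^{c\varpi_2}):c\in\Cb\},
\]
where $\varpi_1,\varpi_2$ are the periods of $dz/w^2$. Near $(1,1)$ this is the graph of $y_2=y_1^{\varpi_2/\varpi_1}$. This function is not algebraic, because $\varpi_2/\varpi_1\notin\mathbb R$.

We work with germs at the point $m_0\in\cM$ given by $y=(1,1)$, using the $g_k$ as coordinates. Let $\cZ$ be an irreducible component of the hypersurface $\cZ_{012}$ that contains $\mathcal E$. It has two properties.

First, $\cZ$ lies in no algebraic hypersurface. Otherwise it would be a local branch of that hypersurface, and hence semialgebraic. Its intersection $\mathcal E$ with the torus would be semialgebraic too. This is impossible, since a holomorphic function with semialgebraic graph is algebraic.

Second, $\cZ$ lies in none of $\cZ_{023}$, $\cZ_{123}$, $\cZ_{013}$. The first two do not contain $m_0$, where their problems are solved by $z^{L_{02}}$ and $z^{L_{12}}$. If $\cZ$ were a component of $\cZ_{013}$, it would be defined by a condition on $g_0,g_1$ alone. It is also invariant under $g_k\mapsto b_-g_kb_+$ for $b_\pm$ close to $1$. The semisimple conjugacy class of $g_1^{-1}g_0$ is constant on the torus, so $\cZ$ would contain the torus. This contradicts the description of $\mathcal E$.

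Suppose now that $\Upsilon$ is of Barnes type on an open set. A factor $G(x)$ or $\Gamma(x)$ has zeros or poles only where $e^{2\pi ix}=1$. Logarithms and polylogarithms of algebraic functions are singular only over algebraic sets. So there is an algebraic hypersurface $\mathcal Y\subset GL_N(\Cb)^4$ such that $\Upsilon$ continues holomorphically and without zeros along every path that avoids $\mathcal Y$. The part of $\cM^\circ$ lying over the complement of $\mathcal Y$ is connected. Hence $d\ln\Upsilon$ is holomorphic at every point of $\cM$ that does not lie over $\mathcal Y$.

By the two properties, there is a point of $\cZ$ near $m_0$ outside $\mathcal Y\cup\cZ_{023}\cup\cZ_{123}\cup\cZ_{013}$. Take a small generic disk centered there. By \eqref{dlog} and Lemma~\ref{residue}, $\oint d\ln\Upsilon=-\oint\omega_{012}\ne0$ on its boundary. This contradiction proves Theorem~\ref{thD}. \qed

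\end{document}
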